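\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\BMOA}{\mathrm{BMOA}}

\begin{document}

\title[The theorems of Nehari, Fefferman and Carleson in $\cD(\mu)$]{The theorems of Nehari, Fefferman and Carleson in the Dirichlet spaces $\cD(\mu)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\mu$ be any finite positive measure on the closed unit disc. We prove that a Hankel form on the Dirichlet space $\cD(\mu)$ is bounded if and only if its symbol satisfies a Carleson measure condition, and if and only if its symbol is the Riesz projection of a multiplier of the harmonic space $\cD^h(\mu)$. We describe the weak product $\cD(\mu)\odot\cD(\mu)$ intrinsically, in terms of capacity. We also show that the Taylor series of every function in $\cD(\mu)$ converges on the circle outside a polar set, and that no smaller class of exceptional sets has this property. All constants are independent of $\mu$.
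\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns three basic facts about the Hardy space $H^2$: the description of bounded Hankel forms due to Nehari and Fefferman, the square function description of $H^1=H^2\cdot H^2$, and Carleson's convergence theorem. We show that each of them holds in every Dirichlet space $\cD(\mu)$. The passage from $H^2$ to $\cD(\mu)$ relies on estimates for the local Dirichlet integral that are valid at every single point.

Let $m$ be arc length on the unit circle $\T$ and let $A$ be area on the unit disc $\D$, both normalized to have mass one. We write $P_+$ for the orthogonal projection of $L^2=L^2(m)$ onto $H^2$, we put $P_-=I-P_+$, and we denote by $u(z)$ the Poisson integral of $u$. The local Dirichlet integral of $u\in L^2$ at $\zeta\in\overline\D$ is
\begin{equation}\label{local}
\cD_\zeta(u):=\inf_{c\in\C}\int_\T\frac{|u(\xi)-c|^2}{|\xi-\zeta|^2}\,dm(\xi).
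\end{equation}
When it is finite, the infimum is attained only at $c=u(\zeta)$. For $\zeta\in\T$ this denotes the radial limit, which then exists. Thus \eqref{local} is the quantity studied by Richter and Sundberg \cite{RS1}.

Throughout, $\mu$ is a finite positive Borel measure on $\overline\D$. The harmonic space $\cD^h(\mu)$ is the set of $u\in L^2$ such that
\[
\|u\|_\mu^2:=\|u\|_2^2+\int_{\overline\D}\cD_\zeta(u)\,d\mu(\zeta)<\infty,
\]
and $\cD(\mu):=\cD^h(\mu)\cap H^2$. Put
\[
w_\zeta(z):=\frac1{1-|\zeta|^2}\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|^2\quad(\zeta\in\D),\qquad
w_\zeta(z):=\frac{1-|z|^2}{|z-\zeta|^2}\quad(\zeta\in\T).
\]
The Littlewood--Paley identity (for $\zeta\in\D$) and \cite{RS1} (for $\zeta\in\T$) give
\begin{equation}\label{area}
\cD_\zeta(f)=\int_\D|f'|^2w_\zeta\,dA,\qquad f\in H^2 .
\end{equation}
Hence $\cD(\mu)$ is the Hilbert space of holomorphic functions with inner product
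\begin{equation}\label{pairing}
\langle f,g\rangle_\mu=f(0)\overline{g(0)}+\int_\D f'\,\overline{g'}\,W\,dA,\qquad W:=w_0+\int w_\zeta\,d\mu(\zeta).
\end{equation}
The weight $W$ is positive, superharmonic and integrable. For $\mu=0$ we get $H^2$, and for $\mu=m$ the classical Dirichlet space $\cD$. Measures on $\T$ give Richter's models for cyclic analytic $2$-isometries \cite{Ri}. General measures give Aleman's spaces with superharmonic weights \cite{Al}.

El-Fallah, Kellay and Mahzouli \cite{EKM} recently used the local Dirichlet integral to study multipliers of $\cD$, polar sets and cyclicity. Their work on multipliers starts from the fact that a bounded $f\in\cD$ is a multiplier exactly when $\cD_\zeta(f)\,dm(\zeta)$ is a Carleson measure. Our main theorem identifies, for every $\mu$, what this Carleson condition means when $f$ is allowed to be unbounded.

\subsection{Hankel forms and multipliers}

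Let $\cX(\mu)$ be the space of symbols $b\in\cD(\mu)$ of bounded Hankel forms, that is, those for which
\[
\|b\|_{\cX}:=\sup\big\{|\langle pq,b\rangle_\mu| :\ p,q\text{ polynomials},\ \|p\|_\mu\le1,\ \|q\|_\mu\le1\big\}<\infty .
\]
Let $\nu$ be a positive measure on $\overline\D$ with $\nu|_\T\ll\mu$. We denote by $[\nu]$ the least constant $C$ such that $\|f\|_{L^2(\nu)}\le C\|f\|_\mu$ for all $f\in\cD(\mu)$, and we call $\nu$ a Carleson measure for $\cD(\mu)$ if $[\nu]<\infty$. A function $u$ is a multiplier of $\cD^h(\mu)$ if $u\cD^h(\mu)\subset\cD^h(\mu)$, and $\|u\|_\cM$ is then the norm of the multiplication operator. On $\BMOA$ we use the Garsia seminorm, $\|b\|_*^2:=\sup_{a\in\D}(1-|a|^2)\cD_a(b)$.

\begin{thm}\label{main}
Let $b\in\cD(\mu)$. The four conditions below are equivalent.
\begin{enumerate}
\item $b\in\cX(\mu)$.
\item $|b'|^2W\,dA$ is a Carleson measure for $\cD(\mu)$.
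\item $b\in\BMOA$ and $\cD_\zeta(b)\,d\mu(\zeta)$ is a Carleson measure for $\cD(\mu)$.
\item $b=P_+u$ for some multiplier $u$ of $\cD^h(\mu)$.
\end{enumerate}
Moreover, with absolute constants,
\[
\|b\|_\cX\asymp|b(0)|+\big[|b'|^2W\,dA\big]\asymp|b(0)|+\|b\|_*+\big[\cD_\zeta(b)\,d\mu\big]\asymp\inf_{P_+u=b}\|u\|_\cM .
\]
\end{thm}

For $\mu=0$ the multipliers of $\cD^h(\mu)=L^2$ are the bounded functions, and the statement consists of the theorems of Nehari and Fefferman; see \cite{Ga}. For $\mu=m$, up to the choice of an equivalent inner product, (1)$\iff$(2) is the theorem of Arcozzi, Rochberg, Sawyer and Wick \cite{ARSW1}; see \cite{CO} for another proof. Hankel forms on more general spaces are studied in \cite{RS2,AHMR}. To our knowledge, their symbols had not been described for general $\mu$, and the Nehari condition (4) is new even for $\cD$.

To prove (1)$\Rightarrow$(2) we factor test functions through a majorant and use a weighted estimate for a projection. This scheme goes back to the work of Maz'ya and Verbitsky on Schr\"odinger forms \cite{MV}, where explicit potentials are available. For general $\mu$ we have no formula for the potentials or for the Bergman kernel of $W$. We use instead majorants with values in a sector, together with a $\bar\partial$-estimate which requires only that $W$ be superharmonic.

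Condition (4) comes from the following pointwise form of Nehari's theorem, in which no measure appears.

\begin{thm}\label{nehari}
For every $\varphi\in L^\infty$ there is $u\in L^\infty$ such that $P_+u=P_+\varphi$, $\|u\|_\infty\le7\|\varphi\|_\infty$ and
\[
\cD_\zeta(u)\le5\,\cD_\zeta(P_+\varphi)\qquad\text{for all }\zeta\in\overline\D .
\]
\end{thm}

Thus one bounded symbol serves for all the spaces $\cD(\mu)$ at once. We obtain it from a unimodular symbol of Adamyan, Arov and Krein \cite{AAK}. The idea that one half of the Fourier series of such a function controls the other half is due to Peller and Khrushchev \cite{PK}. A decomposition of Fefferman--Stein type for the spaces $Q_p$ was obtained in a different way by Nicolau and Xiao \cite{NX}.

\subsection{The weak product}

The counterpart of $H^1$ is the weak product $\cD(\mu)\odot\cD(\mu)$. It consists of the functions $h$ for which
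\[
\|h\|_\odot:=\inf\Big\{\sum_j\|f_j\|_\mu\|g_j\|_\mu:\ h=\sum_jf_jg_j,\ f_j,g_j\in\cD(\mu)\Big\}<\infty .
\]
The problem of describing $\cD\odot\cD$ without reference to factorizations goes back to \cite{ARSW2}. Our description uses the capacity of $\cD(\mu)$. For an open set $O\subset\T$, call $u\in\cD^h(\mu)$ admissible if $u\ge0$ a.e.\ and $u\ge1$ a.e.\ on $O$, and let $c_\mu(O)$ be the infimum of $\|u\|_\mu^2$ over admissible $u$. For any $E\subset\T$, let $c_\mu(E)$ be the infimum of $c_\mu(O)$ over open $O\supset E$.

Let $\omega_z$ be harmonic measure at $z$, and let $\widehat O:=\{z\in\D:\omega_z(O)>1/2\}$ be the tent over $O$. For $h$ holomorphic in $\D$, set
\[
N_\mu(h):=\int_0^\infty\inf_{O\text{ open}}\Big(c_\mu(O)+\frac1{t^2}\int_{\D\setminus\widehat O}|h'|^2W\,dA\Big)\,dt .
\]
This quantity plays the role of the $L^1$ norm of Lusin's area function.

\begin{thm}\label{weak}
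For $h$ holomorphic in $\D$, the four conditions below are equivalent.
\begin{enumerate}
\item $h\in\cD(\mu)\odot\cD(\mu)$.
\item $h'=fg'$ for some $f,g\in\cD(\mu)$.
\item $N_\mu(h)<\infty$.
\item $h=fg$ for some $f,g\in\cD(\mu)$.
\end{enumerate}
Moreover, $\|h\|_\odot\asymp|h(0)|+N_\mu(h)$ with absolute constants.
\end{thm}

The equivalence (1)$\iff$(4) is known from the theory of complete Pick spaces \cite{Sh,JM,Ha}, which we do not use. The equivalence (1)$\iff$(2) is related to work of Calder\'on \cite{Cal} for $\mu=0$, and for $\mu=m$ its version with sums of products is in \cite{ARSW1}. Condition (3) appears to be new even for $\cD$. We also obtain Fefferman's duality for every $\mu$.

\begin{cor}\label{dual}
Under the pairing \eqref{pairing}, which converges absolutely, the dual of $\cD(\mu)\odot\cD(\mu)$ is the space of functions $b$ satisfying the conditions of Theorem \ref{main}.
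\end{cor}

\subsection{Polar sets and Taylor series}

A set $E\subset\T$ is polar if $c_\mu(E)=0$. A sufficient condition for polarity is given in \cite{EKM}, in connection with the Brown--Shields conjecture. That conjecture has since been disproved by Chen, Fang and Guo \cite{CFG}, and we do not treat cyclicity here. Our last theorem shows that polar sets give the exact answer to another classical problem. Let $S_nf$ be the Taylor polynomial of $f$ of degree $n$, and let $S^*f:=\sup_n|S_nf|$, which is defined at every point of $\T$.

\begin{thm}\label{taylor}
For every $f\in\cD(\mu)$, the Taylor series of $f$ converges on $\T$ outside a polar set, and
\begin{equation}\label{maximal}
\int_0^\infty c_\mu\big(\{S^*f>t\}\big)\,t\,dt\lesssim\|f\|_\mu^2 .
\end{equation}
Conversely, if $E$ is polar, then the Taylor series of some $f\in\cD(\mu)$ diverges at every point of $E$.
\end{thm}

For $\mu=m$ the convergence statement is Beurling's theorem \cite{Be}, and for standard radial weights it is due to Salem and Zygmund \cite{SZ}. For $\mu=0$ it is the theorem of Carleson \cite{Ca,Hu}, which we use in the proof. Boundary limits in $\cD(\mu)$ are studied in \cite{RS1,Gu}. Note that Taylor series need not converge in the norm of $\cD(\mu)$, even when $\mu=\delta_1$; see \cite{MR}. Proposition \ref{energy} makes the exceptional sets concrete by an explicit necessary and sufficient condition for a closed set to be polar.

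\medskip

Section 2 collects elementary properties of the local Dirichlet integral and constructs the majorants. Theorem \ref{nehari} is proved in Section 3, and Theorem \ref{weak} in Section 4. Section 5 contains the estimate for the Bergman projection and the proofs of Theorem \ref{main} and Corollary \ref{dual}. Section 6 deals with Taylor series and polar sets.

\medskip

\noindent\emph{Notation.} The constants hidden in $\lesssim$ and $\asymp$ are always absolute. We write $\tilde u$ for the conjugate function, $u_r(z)=u(rz)$ for dilations, and $\partial,\bar\partial$ for the Wirtinger derivatives. The norm and inner product of $L^2(W\,dA)$ are $\|\cdot\|_W$ and $\langle\cdot,\cdot\rangle_W$.

\section{\bf Preliminaries on the local Dirichlet integral}

For $a\in\D$ let $\tau_a(z)=(a-z)/(1-\bar az)$. The local Dirichlet integral at $a$ is a multiple of a variance:
\begin{equation}\label{variance}
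\begin{split}
(1-|a|^2)\cD_a(u)&=\int|u|^2d\omega_a-|u(a)|^2=\|u\circ\tau_a-u(a)\|_2^2\\
&=\frac12\iint|u(\xi)-u(\eta)|^2\,d\omega_a(\xi)\,d\omega_a(\eta).
\end{split}
\end{equation}
For $f\in H^2$ and $\zeta\in\overline\D$, we have $\cD_\zeta(f)<\infty$ if and only if
\begin{equation}\label{quotient}
f=c+(z-\zeta)g\quad\text{with }c\in\C,\ g\in H^2 .
\end{equation}
In that case $c=f(\zeta)$ and $\cD_\zeta(f)=\|g\|_2^2$. (When $\zeta\in\T$, use the fact that $z-\zeta$ is outer.) We denote by $L$ the backward shift, $Lf=(f-f(0))/z$.

\subsection{Basic properties}

The next lemma is standard. We include the short proof.

\begin{lem}\label{basic}
Let $u,u_k,v_j\in L^2$ and $\zeta\in\overline\D$.
\begin{enumerate}
\item If $\zeta\in\T$, then $r\cD_{r\zeta}(u)\le\cD_\zeta(u)$ for $0<r<1$, and $\cD_{r\zeta}(u)\to\cD_\zeta(u)$ as $r\to1$.
\item $\cD_\zeta(u)=\cD_\zeta(P_+u)+\cD_\zeta(P_-u)$. In particular $\cD_\zeta(\tilde u)=\cD_\zeta(u)$.
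\item If $\sum_j|v_j(\xi)-v_j(\eta)|^2\le\sum_k|u_k(\xi)-u_k(\eta)|^2$ for a.e.\ $(\xi,\eta)\in\T^2$, then $\sum_j\cD_\zeta(v_j)\le\sum_k\cD_\zeta(u_k)$.
\item $\cD_\zeta(u_r)\le4\cD_\zeta(u)$ for $0<r<1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The inequality follows from $|\xi-r\zeta|^2\ge r|\xi-\zeta|^2$. If $\cD_{r\zeta}(u)$ is bounded along a sequence $r\to1$, so are the minimizing constants $u(r\zeta)$. Passing to a subsequence along which they converge and using Fatou's lemma, we get $\cD_\zeta(u)\le\liminf_{r\to1}\cD_{r\zeta}(u)$.

(2), (3) For $\zeta\in\D$ these follow from \eqref{variance}. For $\zeta\in\T$ they then follow from (1).

(4) By (2) we may assume that $u=f$ has the form \eqref{quotient}. Then
\[
f_r-f_r(\zeta)=(z-\zeta)\Big(rg_r-(1-r)\sum_{n\ge1}\zeta^nL^n(g_r)\Big),
\]
and $\|L^n(g_r)\|_2\le r^n\|g\|_2$. So the function in parentheses has norm at most $2\|g\|_2$.
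\end{proof}

By (2), $\cD^h(\mu)$ is a Hilbert space and $\|\tilde u\|_\mu\le\|u\|_\mu$. By (4), $\|u_r\|_\mu\le2\|u\|_\mu$, and so $u_r\to u$ weakly. Since $W$ is integrable, the Fourier series of $u_r$ converges in $\cD^h(\mu)$. Hence trigonometric polynomials are dense in $\cD^h(\mu)$, and polynomials are dense in $\cD(\mu)$. Finally, (3) gives
\begin{equation}\label{lattice}
\Big\|\Big(\sum_k|u_k|^2\Big)^{1/2}\Big\|_\mu^2\le\sum_k\|u_k\|_\mu^2 .
\end{equation}
In particular $c_\mu$ is countably subadditive. We also need the usual strong-type inequality.

\begin{lem}\label{strong}
Let $\Psi:\T\to[0,\infty]$ be lower semicontinuous, and let $u\in\cD^h(\mu)$ satisfy $\Psi\le u$ a.e. Then
\[
\int_0^\infty c_\mu(\{\Psi>t\})\,t\,dt\lesssim\|u\|_\mu^2 .
\]
\end{lem}

\begin{proof}
For $k\in\Z$ let $u_k=\min\{(u-2^{k-1})_+,2^{k-1}\}$. These are nondecreasing functions of $u$ whose sum is $u$, so Lemma \ref{basic}(3) gives $\sum_k\|u_k\|_\mu^2\le\|u\|_\mu^2$. The function $2^{1-k}u_k$ is admissible for the open set $\{\Psi>2^k\}$. Therefore $\sum_k4^kc_\mu(\{\Psi>2^k\})\le4\|u\|_\mu^2$.
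\end{proof}

\subsection{Majorants with values in a sector}

The following construction is an iteration of the kind introduced by Rubio de Francia \cite{RdF}.

\begin{lem}\label{majorant}
Let $v\in\cD^h(\mu)$, $v\neq0$. There is a lower semicontinuous function $u:\T\to[0,\infty]$, with $u\ge|v|$ a.e.\ and $\|u\|_\mu\le3\|v\|_\mu$, such that $G=u+i\tilde u$ has the following properties.
\begin{enumerate}
\item $G\in\cD(\mu)$ and $\|G\|_\mu\le6\|v\|_\mu$.
\item In $\D$ we have $G\ne0$, $|\arg G|<\pi/3$ and $|v(z)|\le|G(z)|$.
\item If $s>0$ and $O=\{u>s/8\}$, then $|G|\le s$ on $\D\setminus\widehat O$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $v=\sum_jp_j$, where the $p_j$ are trigonometric polynomials and $\sum_j\|p_j\|_\mu\le\frac65\|v\|_\mu$. Put $u_{j,0}=|p_j|$ and $u_{j,k+1}=|\tilde u_{j,k}|$. By Privalov's theorem all these functions are H\"older continuous of order $1/2$, and by \eqref{lattice} we have $\|u_{j,k}\|_\mu\le\|p_j\|_\mu$. Define
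\[
u=\sum_j\sum_{k\ge0}3^{-k/2}u_{j,k}.
\]
Then $u$ is lower semicontinuous, $u\ge|v|$ a.e., and $\|u\|_\mu\le3\|v\|_\mu$. This gives (1).

Almost everywhere, $|\tilde u|\le\sum_{j,k}3^{-k/2}u_{j,k+1}\le\sqrt3\,u$. Taking Poisson integrals, we find that $\re G>0$, $\re G\ge|v|$ and $|\im G|\le\sqrt3\,\re G$ in $\D$. Since $G(0)>0$, the maximum principle for $\arg G$ gives (2).

On $\T$ we have $\re(1/G)=u/|G|^2\ge1/(4u)$ a.e. A positive harmonic function dominates the Poisson integral of its boundary values, so $\int u^{-1}d\omega_z\le4/|G(z)|$. If $|G(z)|>s$, Chebyshev's inequality gives $\omega_z(\{u\le s/8\})<1/2$, that is, $z\in\widehat O$.
\end{proof}

\section{\bf Bounded symbols with small local Dirichlet integral}

For $\psi\in L^\infty$ and $g\in H^2$, put $H_\psi g=P_-(\psi g)$ and $T_\psi g=P_+(\psi g)$. Nehari's theorem states that $\|H_\psi\|=\dist(\psi,H^\infty)$, the distance being taken in $L^\infty$.

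\subsection{Unimodular symbols}

The first lemma belongs to the theory of Adamyan, Arov and Krein \cite{AAK}. We prove it in the form that we need.

\begin{lem}\label{aak}
If $\|\psi\|_\infty\le1/3$, then there is $v\in\psi+H^\infty$ such that $|v|=1$ a.e.\ and $\dist(\bar v,H^\infty)\le1/3$.
\end{lem}

\begin{proof}
The operator $B=I-H_\psi^*H_\psi$ is positive and invertible on $H^2$. Let $h=B^{-1}1$ and $\kappa=H_\psi h$. Then $h(0)=\langle h,Bh\rangle>0$. For $n\ge0$,
\[
\int_\T z^n(|h|^2-|\kappa|^2)\,dm=\langle z^nh,h\rangle-\langle H_\psi(z^nh),H_\psi h\rangle=\langle z^nh,1\rangle .
\]
Hence $|h|^2-|\kappa|^2=h(0)$ a.e.

We claim that $h$ is outer. Write $h=\theta h_1$ with $\theta$ inner and $h_1$ outer. Since $H_\psi h=P_-(\theta H_\psi h_1)$, we have $\langle Bh_1,h_1\rangle\le\langle Bh,h\rangle$. By the Cauchy--Schwarz inequality,
\[
|h_1(0)|^2=|\langle h_1,Bh\rangle|^2\le\langle Bh_1,h_1\rangle\langle Bh,h\rangle\le h(0)^2 .
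\]
So $|\theta(0)|=1$, which proves the claim. It follows that $\bar\kappa/h$ lies in the unit ball of $H^\infty$, and it vanishes at $0$. Thus $f=h+\bar\kappa=h(1+\bar\kappa/h)$ is an outer function in $H^2$. Set $v=\bar f/f$.

By definition $\psi h-\kappa\in H^2$. Also $P_+(\bar\psi\kappa)=H_\psi^*\kappa=h-1$, and taking conjugates gives $\psi\bar\kappa-\bar h\in H^2$. Adding, we get $\psi f-\bar f\in H^2$. As $f$ is outer, $\psi-v\in H^\infty$.

In particular $\|H_v\|\le1/3$, so $\|T_vg\|_2^2\ge\frac89\|g\|_2^2$. If $T_{\bar v}g=0$, then $\bar vg\in\overline{zH^2}$, so $fg=\bar f\,\bar vg\in H^1\cap\overline{zH^1}$ and $g=0$. Therefore $T_v$ is invertible, and its adjoint satisfies the same lower bound $\|T_{\bar v}g\|_2^2\ge\frac89\|g\|_2^2$. This means that $\|H_{\bar v}\|\le1/3$, and Nehari's theorem finishes the proof.
\end{proof}

\begin{lem}\label{halves}
Suppose that $|v|=1$ a.e.\ and that both $v$ and $\bar v$ are at distance at most $1/3$ from $H^\infty$. Then
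\[
\cD_\zeta(P_+v)\le4\,\cD_\zeta(P_-v),\qquad\zeta\in\overline\D .
\]
\end{lem}

\begin{proof}
Write $v=c+p+\bar q$ with $c\in\C$ and $p,q\in zH^2$. Since $\bar p=H_{\bar v}1$ and $\bar q=H_v1$, we have $\|p\|_2\le1/3$ and $\|q\|_2\le1/3$. Hence $|c|\ge\sqrt7/3$. Applying $P_-$ to the identity $\bar vv=1$ gives
\[
c\,\bar p+H_{\bar v}p+P_-(\bar v\bar q)=0 .
\]
Consequently $|c|\,\|p\|_2\le\frac13\|p\|_2+\|q\|_2$. As $(\sqrt7-1)/3>1/2$, we obtain $\|p\|_2\le2\|q\|_2$. This is the case $\zeta=0$.

For $a\in\D$, the function $v\circ\tau_a$ satisfies the same hypotheses. Its analytic and antianalytic parts are $p\circ\tau_a$ and $\bar q\circ\tau_a$, up to constants. By \eqref{variance} this gives the case $\zeta=a$. The case $\zeta\in\T$ follows from Lemma \ref{basic}(1).
\end{proof}

\subsection{Proof of Theorem \ref{nehari}}

We may assume that $\|\varphi\|_\infty=1/3$. Let $b=P_+\varphi$, and apply Lemma \ref{aak} to $\psi=\bar\varphi$. The resulting function has the form $v=c+p+\overline{(b-b(0))}$, with $p\in zH^2$ and $|c|\le1$. Put
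\[
u=\bar v-\bar c+b(0)=b+\bar p .
\]
Then $P_+u=b$ and $\|u\|_\infty\le7/3$. By Lemmas \ref{basic}(2) and \ref{halves},
\[
\cD_\zeta(u)=\cD_\zeta(b)+\cD_\zeta(p)\le5\cD_\zeta(b).
\]
This proves the theorem. \qed

\section{\bf Membership in the weak product}

\subsection{A factorization lemma}

The factors are built from an outer function whose local Dirichlet integral can be estimated at every point.

\begin{lem}\label{factor}
Let $G,k\in\cD(\mu)$, where $G$ has no zeros in $\D$, and let
\[
h(z)=G(0)k(0)+\int_0^zG(s)k'(s)\,ds .
\]
Then $h=f_1f_2$, with $f_1,f_2\in\cD(\mu)$ and $\|f_1\|_\mu\|f_2\|_\mu\le5\|G\|_\mu\|k\|_\mu$. If $G$, $1/G$ and $k$ are holomorphic in a neighborhood of $\overline\D$, then so are $f_1$ and $f_2$.
\end{lem}

\begin{proof}
We may assume that $k\ne0$. Replacing $(G,k)$ by $(tG,k/t)$, we may also assume that $\|G\|_\mu=\|k\|_\mu$. Let $\Phi=(h,G^2)$ and
\[
\rho=|\Phi|=(|h|^2+|G|^4)^{1/2}.
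\]
This function is smooth and positive in $\D$. Since $|\Phi'|^2=|G|^2(|k'|^2+4|G'|^2)$ and $|G|^2\le\rho$,
\begin{equation}\label{laplace}
0\le\partial\bar\partial\rho=\frac{|\Phi'|^2}{2\rho}-\frac{|\langle\Phi',\Phi\rangle|^2}{4\rho^3}\le\frac12|k'|^2+2|G'|^2 .
\end{equation}
By Green's formula,
\[
\int_\T\rho(r\xi)\,dm(\xi)=\rho(0)+\int_{r\D}\partial\bar\partial\rho\,\log\frac{r^2}{|z|^2}\,dA,
\]
and this stays bounded as $r\to1$. Hence $h\in H^1$. Apply the same formula to $\rho\circ\tau_a$ and let $r\to1$, which is legitimate because $h\circ\tau_a$ and $G^2\circ\tau_a$ belong to $H^1$. With \eqref{laplace} and \eqref{area} we get
\begin{equation}\label{green}
\frac{1}{1-|a|^2}\Big(\int\rho\,d\omega_a-\rho(a)\Big)=\int_\D\partial\bar\partial\rho\;w_a\,dA\le\frac12\cD_a(k)+2\cD_a(G),\qquad a\in\D .
\end{equation}

Let $F\in H^2$ be the outer function with $|F|^2=\rho$ on $\T$. For each unit vector $e\in\C^2$, the function $\langle\Phi,e\rangle$ is in $H^1$ and is bounded by $|F|^2$ on $\T$, hence also in $\D$. Therefore $\rho\le|F|^2$ in $\D$. Now \eqref{variance} and \eqref{green} give
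\[
\cD_\zeta(F)\le\frac12\cD_\zeta(k)+2\cD_\zeta(G)
\]
for $\zeta\in\D$, and Lemma \ref{basic}(1) extends this to $\zeta\in\T$. Since $\rho(0)\le\frac12|k(0)|^2+2|G(0)|^2$, the case $a=0$ of \eqref{green} also gives $\|F\|_2^2\le\frac12\|k\|_2^2+2\|G\|_2^2$. Altogether,
\[
\|F\|_\mu^2\le\tfrac52\|k\|_\mu^2 .
\]

In $\D$ we have $|G|\le|F|$ and $|h|\le|F|^2$. Hence $|h(0)/F(0)|\le|k(0)|$ and
\[
\Big|\Big(\frac hF\Big)'\Big|=\Big|\frac GF\,k'-\frac h{F^2}\,F'\Big|\le|k'|+|F'| .
\]
So $\|h/F\|_\mu\le\|k\|_\mu+\|F\|_\mu$. Take $f_1=F$ and $f_2=h/F$, and note that $\sqrt{5/2}+5/2<5$.

Under the last hypothesis of the lemma, $\log\rho$ is real analytic on $\T$. Then $\log F$ extends holomorphically across $\T$, and so do $f_1$ and $f_2$.
\end{proof}

\subsection{Proof of Theorem \ref{weak}}

We may assume that $h$ is not constant. Put $d\sigma=|h'|^2W\,dA$.

(1)$\Rightarrow$(2). Let $h=\sum_jf_jg_j$, with $\|f_j\|_\mu=\|g_j\|_\mu$ and $M=\sum_j\|f_j\|_\mu^2<\infty$. Then $|h(0)|\le M$. On $\T$ define $v=(\sum_j(|f_j|^2+|g_j|^2))^{1/2}$, so that $\|v\|_\mu^2\le2M$ by \eqref{lattice}. Let $G$ be the majorant of $v$ given by Lemma \ref{majorant}. By Minkowski's inequality,
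\[
\Big(\sum_j(|f_j(z)|^2+|g_j(z)|^2)\Big)^{1/2}\le\int v\,d\omega_z\le|G(z)|,\qquad z\in\D .
\]
Hence $|h'/G|^2\le\sum_j(|f_j'|^2+|g_j'|^2)$. If $k$ is the primitive of $h'/G$ vanishing at $0$, then $h'=Gk'$ and $\|G\|_\mu\|k\|_\mu\le12M$.

(2)$\Rightarrow$(3). Let $h'=fg'$, normalized so that $\|f\|_\mu=\|g\|_\mu$. Apply Lemma \ref{majorant} to $f$, and consider the open sets $O_t=\{u>\sqrt t/8\}$. Outside $\widehat O_t$ we have $|G|^2\le t$. By Lemma \ref{strong} and Fubini's theorem,
\[
N_\mu(h)\le\int_0^\infty c_\mu(O_t)\,dt+\int_0^\infty\sigma(\{|G|^2\le t\})\,\frac{dt}{t^2}\lesssim\|u\|_\mu^2+\int_\D\frac{d\sigma}{|G|^2}.
\]
Since $|h'/G|\le|g'|$, this gives $N_\mu(h)\lesssim\|f\|_\mu\|g\|_\mu$. Together with the first step, it shows that $|h(0)|+N_\mu(h)\lesssim\|h\|_\odot$.

(3)$\Rightarrow$(4). Fix $M>|h(0)|+N_\mu(h)$. The integrand in the definition of $N_\mu(h)$ is a nonincreasing function of $t$. Evaluating it at $t=4^j$, we find open sets $O_j$ and admissible functions $u_j$ for them such that
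\[
\sum_{j\in\Z}\Big(4^j\|u_j\|_\mu^2+4^{-j}\sigma(\D\setminus\widehat O_j)\Big)\le2M .
\]
Let $u=(M+\sum_j4^ju_j^2)^{1/2}$ and $G=u+i\tilde u$. By \eqref{lattice}, $\|G\|_\mu^2\le12M$. We have $\re G\ge\sqrt M$ in $\D$, and $\re G>2^{j-1}$ on $\widehat O_j$. So the set where $2^{j-2}<|G|\le2^{j-1}$ does not meet $\widehat O_j$, and
\[
\int_\D\frac{d\sigma}{|G|^2}\le16\sum_j4^{-j}\sigma(\D\setminus\widehat O_j)\le32M .
\]
Define $k$ by $k'=h'/G$ and $k(0)=h(0)/G(0)$. Then $\|k\|_\mu^2\le33M$. By Lemma \ref{factor}, $h=f_1f_2$ with $\|f_1\|_\mu\|f_2\|_\mu\lesssim M$.

The implication (4)$\Rightarrow$(1) is trivial, and the last estimate gives $\|h\|_\odot\lesssim|h(0)|+N_\mu(h)$. \qed

\section{\bf Hankel forms and multipliers}

\subsection{A weighted estimate for the Bergman projection}

Let $A^2_W$ be the closed subspace of holomorphic functions in $L^2(W\,dA)$, and let $\Pi$ be the orthogonal projection onto it. We estimate $\Pi$ by a twisted $\bar\partial$-argument, in the spirit of Berndtsson and Charpentier \cite{BC}. It rests on the following inequality of Hardy type.

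\begin{lem}\label{hardy}
Let $G$ be holomorphic and zero-free in $\D$, with $|\arg G|<\pi/3$. Then
\[
\int_\D\Big|\frac{G'}G\Big|^2|\psi|^2\,\frac{dA}W\le\frac{16}9\int_\D|\partial\psi|^2\,\frac{dA}W,\qquad\psi\in C_c^\infty(\D).
\]
\end{lem}

\begin{proof}
Near the support of $\psi$, the radial mollifications of $W$ are superharmonic and uniformly bounded away from $0$, and they converge to $W$ pointwise. So we may assume that $W$ is smooth there. Then $\varphi=-\log W$ is subharmonic. Put
\[
\chi=\psi/\sqrt W,\qquad X=\partial-\tfrac12(\partial\varphi),\qquad Y=\bar\partial+\tfrac12(\bar\partial\varphi),
\]
so that $X\chi=\partial\psi/\sqrt W$. In this proof all norms are those of $L^2(dA)$.

The formal adjoint of $X$ is $-Y$, and $XY-YX=\partial\bar\partial\varphi\ge0$. Integration by parts therefore gives $\|Y\chi\|\le\|X\chi\|$. Moreover $\partial|\chi|^2=\bar\chi\,X\chi+\chi\,\overline{Y\chi}$, so the Lipschitz function $\eta=|\chi|$ satisfies $|\nabla\eta|\le|X\chi|+|Y\chi|$ a.e. Hence
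\begin{equation}\label{dia}
\|\nabla\eta\|\le2\|X\chi\| .
\end{equation}

The function $\arg G$ is harmonic, and $|\nabla\arg G|=|G'/G|$. Thus the positive function $y=\cos(\frac32\arg G)$ satisfies $-\Delta y=\frac94|G'/G|^2y$. Another integration by parts gives
\[
\|\nabla\eta\|^2-\frac94\Big\|\frac{G'}G\,\eta\Big\|^2=\Big\|y\,\nabla\frac\eta y\Big\|^2\ge0 .
\]
Combining this with \eqref{dia} proves the lemma.
\end{proof}

\begin{lem}\label{bergman}
Let $G$ be as in Lemma \ref{hardy}, and suppose that $G$ and $1/G$ are bounded. Then
\[
\|(\Pi\Gamma)/G\|_W\le6\,\|\Gamma/G\|_W,\qquad\Gamma\in L^2(W\,dA).
\]
\end{lem}

\begin{proof}
By Weyl's lemma, a function in $L^2(W\,dA)$ is holomorphic if and only if it is orthogonal to all the functions $(\partial\phi)/W$ with $\phi\in C_c^\infty(\D)$. These functions are therefore dense in $(A^2_W)^\perp$. The smooth function $g=1/|G|$ is bounded above and below, so it suffices to consider
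\[
\Gamma=q+(\partial\phi)/W,\qquad q=\Pi\Gamma\in A^2_W,\quad\phi\in C_c^\infty(\D).
\]
Put $\psi=g\phi$, $\alpha=(\partial\psi)/W$ and $\beta=\psi\,(\partial\log g)/W$. Since $|\partial\log g|=\frac12|G'/G|$, Lemma \ref{hardy} says that $\|\beta\|_W\le\frac23\|\alpha\|_W$. We have
\[
g\,\frac{\partial\phi}W=\alpha-\beta,\qquad\frac{\partial(g^2\phi)}W=g(\alpha+\beta).
\]
The second of these functions is orthogonal to $q$. Hence
\[
\langle g\Gamma,\alpha+\beta\rangle_W=\langle\alpha-\beta,\alpha+\beta\rangle_W .
\]
Taking real parts, we obtain
\[
\|\alpha\|_W^2-\|\beta\|_W^2\le\|g\Gamma\|_W\big(\|\alpha\|_W+\|\beta\|_W\big).
\]
Thus $\|\alpha\|_W\le3\|g\Gamma\|_W$ and $\|\alpha-\beta\|_W\le5\|g\Gamma\|_W$. Since $gq=g\Gamma-(\alpha-\beta)$, the result follows.
\end{proof}

\subsection{Carleson measures and the local Dirichlet integral}

For $a\in\D$ let $Q_a=\{z\in\D:|z-a|<2(1-|a|)\}$, and let $dA_1=(1-|z|^2)\,dA$. We use two classical facts about $\BMOA$ \cite[Chapters II and VI]{Ga}. First, for $b\in H^2$,
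\begin{equation}\label{bmo}
\|b\|_*^2\asymp\sup_{a\in\D}\frac1{1-|a|}\int_{Q_a}|b'|^2dA_1\asymp\sup_{g\in H^2,\ \|g\|_2\le1}\int_\D|gb'|^2dA_1 .
\end{equation}
Second, by Fefferman's theorem, each $b\in\BMOA$ is of the form $P_+\varphi$ with $\|\varphi\|_\infty\lesssim|b(0)|+\|b\|_*$.

The inequalities $1-x\le\log(1/x)\le(1-x)/x$ give
\begin{equation}\label{kernel}
\frac{1-|z|^2}{|1-\bar\zeta z|^2}\le w_\zeta(z)\le\frac{1-|z|^2}{|z-\zeta|^2},\qquad\zeta\in\overline\D .
\end{equation}
Define
\[
V(z)=1+\int_{\overline\D}\frac{d\mu(\zeta)}{|1-\bar\zeta z|^2},\qquad e_a(z)=\frac{1-|a|^2}{1-\bar az}.
\]
If $z\in Q_a$ and $\zeta\in\overline\D$, then $|1-\bar\zeta z|\le3|1-\bar\zeta a|$. Therefore
\begin{equation}\label{box}
W\ge(1-|z|^2)V\ \text{ in }\D,\qquad V\ge V(a)/9\ \text{ and }\ |e_a|\ge1/3\ \text{ on }Q_a .
\end{equation}
By \eqref{quotient}, $\cD_\zeta(e_a)=|a|^2(1-|a|^2)/|1-\bar a\zeta|^2$. Hence
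\begin{equation}\label{test}
\|e_a'\|_W^2=|a|^2(1-|a|^2)V(a),\qquad\|e_a\|_\mu^2\le(1-|a|^2)V(a).
\end{equation}

\begin{lem}\label{twomeasures}
For $b\in\cD(\mu)$ we have $\big[|b'|^2W\,dA\big]\asymp\|b\|_*+\big[\cD_\zeta(b)\,d\mu\big]$.
\end{lem}

\begin{proof}
Let $K=[|b'|^2W\,dA]$. Testing on $e_a$ and using \eqref{box} and \eqref{test}, we get
\[
\int_{Q_a}|b'|^2dA_1\le81K^2(1-|a|^2).
\]
By \eqref{bmo}, $\|b\|_*\lesssim K$. So we may assume that $b\in\BMOA$.

Let $f\in\cD(\mu)$, let $\zeta$ satisfy $\cD_\zeta(f)<\infty$, and let $g$ be as in \eqref{quotient}. By \eqref{kernel} and \eqref{bmo},
\[
\int_\D|f-f(\zeta)|^2|b'|^2w_\zeta\,dA\le\int_\D|gb'|^2dA_1\lesssim\|b\|_*^2\,\cD_\zeta(f).
\]
Consider the $L^2$ space of the measure $|b'(z)|^2w_\zeta(z)\,dA(z)\,d(\delta_0+\mu)(\zeta)$. We have just shown that $f(z)-f(\zeta)$ has norm $\lesssim\|b\|_*\|f\|_\mu$ in this space. The squares of the norms of $f(z)$ and of $f(\zeta)$ are, respectively,
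\[
\int_\D|fb'|^2W\,dA\qquad\text{and}\qquad|f(0)|^2\cD_0(b)+\int|f(\zeta)|^2\cD_\zeta(b)\,d\mu(\zeta).
\]
Since $\cD_0(b)\le\|b\|_*^2$, the lemma follows from the triangle inequality.
\end{proof}

The next lemma is the analogue of \cite[Lemma 5.1]{EKM} for harmonic functions and general measures.

\begin{lem}\label{multiplier}
For $u\in\cD^h(\mu)$ we have $\|u\|_\cM\asymp\|u\|_\infty+\big[\cD_\zeta(u)\,d\mu\big]$.
\end{lem}

\begin{proof}
From $\|u^n\|_2\le\|u^n\|_\mu\le\|u\|_\cM^n$ we get $\|u\|_\infty\le\|u\|_\cM$. So we may assume that $u$ is bounded. Let $f\in\cD^h(\mu)$. For $\mu$-a.e.\ $\zeta$, both $\cD_\zeta(f)$ and $\cD_\zeta(u)$ are finite. Write $uf=f(\zeta)u+u\,(f-f(\zeta))$, and estimate the last term by taking $c=0$ in \eqref{local}. This gives
\begin{equation}\label{leibniz}
\big|\cD_\zeta(uf)^{1/2}-|f(\zeta)|\,\cD_\zeta(u)^{1/2}\big|\le\|u\|_\infty\cD_\zeta(f)^{1/2}.
\end{equation}
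Take norms in $L^2(\mu)$. The lemma follows, because by Lemma \ref{basic}(2) a Carleson measure for $\cD(\mu)$ satisfies the same inequality on $\cD^h(\mu)$, up to a factor $\sqrt2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

(2)$\Rightarrow$(1). For polynomials $p$ and $q$,
\[
|\langle pq,b\rangle_\mu|\le|p(0)q(0)b(0)|+\|p'\|_W\|qb'\|_W+\|q'\|_W\|pb'\|_W .
\]
Hence $\|b\|_\cX\le|b(0)|+2[|b'|^2W\,dA]$.

(1)$\Rightarrow$(2). Clearly $|b(0)|\le\|b\|_\cX$. The inequality
\[
|\langle f_1f_2,b\rangle_\mu|\le\|b\|_\cX\|f_1\|_\mu\|f_2\|_\mu
\]
extends to functions $f_1,f_2$ holomorphic near $\overline\D$, since their Taylor series converge in $C^1(\overline\D)$.

Let $f\in\cD(\mu)$, $f\ne0$. Let $G$ be its majorant from Lemma \ref{majorant}, and fix $r\in(0,1)$. Given a polynomial $q$, let $h$ and $k$ be the primitives of $q$ and $q/G_r$ that vanish at $0$. Lemma \ref{factor}, applied to $G_r$ and $k$, writes $h$ as a product of two functions holomorphic near $\overline\D$. We deduce that
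\begin{equation}\label{key}
|\langle q,b'\rangle_W|=|\langle h,b\rangle_\mu|\le5\,\|b\|_\cX\,\|G_r\|_\mu\,\|q/G_r\|_W .
\end{equation}
Polynomials are dense in $A^2_W$, because they are dense in $\cD(\mu)$. As $1/G_r$ is bounded, \eqref{key} holds for all $q\in A^2_W$.

Now take $q=\Pi(|G_r|^2b')$. Then $\langle q,b'\rangle_W=\|G_rb'\|_W^2<\infty$, and Lemma \ref{bergman} gives $\|q/G_r\|_W\le6\|G_rb'\|_W$. Therefore
\[
\|G_rb'\|_W\le30\,\|b\|_\cX\|G_r\|_\mu\le360\,\|b\|_\cX\|f\|_\mu .
\]
Let $r\to1$. Since $|f|\le|G|$, Fatou's lemma gives $\|fb'\|_W\le360\,\|b\|_\cX\|f\|_\mu$.

(2)$\iff$(3). This is Lemma \ref{twomeasures}.

(3)$\Rightarrow$(4). By Fefferman's theorem and Theorem \ref{nehari}, there is a function $u$ with
\[
P_+u=b,\qquad\|u\|_\infty\lesssim|b(0)|+\|b\|_*,\qquad\cD_\zeta(u)\le5\cD_\zeta(b)\quad(\zeta\in\overline\D).
\]
Then $u\in\cD^h(\mu)$, and Lemma \ref{multiplier} gives $\|u\|_\cM\lesssim|b(0)|+\|b\|_*+[\cD_\zeta(b)\,d\mu]$.

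(4)$\Rightarrow$(3). If $b=P_+u$, then $\cD_\zeta(b)\le\cD_\zeta(u)$ by Lemma \ref{basic}(2). By \eqref{variance} this gives $\|b\|_*\le\|u\|_\infty$, and clearly $|b(0)|\le\|u\|_\infty$. It remains to apply Lemma \ref{multiplier}. \qed

\subsection{Proof of Corollary \ref{dual}}

Let $b\in\cX(\mu)$ and $h=\sum_jf_jg_j$. By the Cauchy--Schwarz inequality and Theorem \ref{main},
\[
\int_\D|h'b'|\,W\,dA\lesssim\|b\|_\cX\sum_j\|f_j\|_\mu\|g_j\|_\mu .
\]
So the pairing converges absolutely and defines a functional of norm $\lesssim\|b\|_\cX$.

Conversely, let $\Lambda$ be a bounded functional on the weak product. Since $\|f\|_\odot\le\|f\|_\mu$, its restriction to $\cD(\mu)$ is given by some $b\in\cD(\mu)$, and $\|b\|_\cX\le\|\Lambda\|$. The functional defined by $b$ agrees with $\Lambda$ on polynomials, which are dense in the weak product. \qed

\subsection{Remarks and examples}

{\bf 1.} The multiplier algebra of $\cD(\mu)$ is $H^\infty\cap\cX(\mu)$. Indeed, by \eqref{leibniz}, a bounded $b\in\cD(\mu)$ is a multiplier exactly when it satisfies condition (3) of Theorem \ref{main}.

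{\bf 2.} If $\mu$ is a finite sum of point masses on $\T$, then evaluation at each atom is bounded on $\cD(\mu)$, by \eqref{quotient}. Hence $\cX(\mu)=\BMOA\cap\cD(\mu)$.

{\bf 3.} Let $E$ be an $\mathcal L_1$-set in the sense of \cite{EKM}, let $0<\alpha<1/2$, and let $f_{\alpha,E}$ be the outer function with modulus $\dist(\cdot,E)^\alpha$. By \cite[Theorem 1.1]{EKM}, $\cD_\zeta(f_{\alpha,E})$ is comparable to $\dist(\zeta,E)^{2\alpha-1}$ on $\T\setminus E$. Suppose that $\mu$ is carried by $\T\setminus E$. Then $f_{\alpha,E}$ belongs to $\cX(\mu)$, or equivalently is a multiplier of $\cD(\mu)$, if and only if $\dist(\cdot,E)^{2\alpha-1}d\mu$ is a Carleson measure for $\cD(\mu)$.

\section{\bf Taylor series and polar sets}

\subsection{The local Dirichlet integral of the maximal remainder}

For $f\in H^2$ put $Rf=\sup_{n\ge0}|L^nf|$. Since $S_nf=f-z^{n+1}L^{n+1}f$, we have
\[
S^*f\le2Rf\quad\text{and}\quad Rf\le|f|+S^*f\qquad\text{a.e.\ on }\T .
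\]
The Carleson--Hunt theorem \cite{Ca,Hu} is therefore the inequality
\begin{equation}\label{CH}
\|Rf\|_2\lesssim\|f\|_2,\qquad f\in H^2 .
\end{equation}
We work with the remainders because, unlike the partial sums, they commute with difference quotients.

\begin{lem}\label{remainder}
For $f\in H^2$ and $\zeta\in\overline\D$ we have $\cD_\zeta(Rf)\lesssim\cD_\zeta(f)$.
\end{lem}

\begin{proof}
Let $f=c_0+(z-\zeta)g$ with $g\in H^2$. Then $Lf=g(0)+(z-\zeta)Lg$, and by induction
\[
L^nf=c_n+(z-\zeta)L^ng,\qquad c_n=\widehat g(n-1),\quad n\ge1 .
\]
The number $c=\sup_{n\ge0}|c_n|$ is finite, and $|Rf(\xi)-c|\le|\xi-\zeta|\,Rg(\xi)$ for a.e.\ $\xi\in\T$. By \eqref{local} and \eqref{CH}, $\cD_\zeta(Rf)\le\|Rg\|_2^2\lesssim\|g\|_2^2=\cD_\zeta(f)$.
\end{proof}

\subsection{Proof of Theorem \ref{taylor}}

By \eqref{CH} and Lemma \ref{remainder}, $\|Rf\|_\mu\lesssim\|f\|_\mu$. The function $S^*f$ is lower semicontinuous on $\T$ and is bounded by $2Rf$ a.e. So \eqref{maximal} follows from Lemma \ref{strong}.

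For $t>0$ and every polynomial $p$,
\[
\Big\{\zeta\in\T:\ \limsup_{n,k\to\infty}|S_nf(\zeta)-S_kf(\zeta)|>2t\Big\}\subset\{S^*(f-p)>t\}.
\]
By \eqref{maximal}, the set on the right has capacity $\lesssim t^{-2}\|f-p\|_\mu^2$. Since polynomials are dense, the set on the left is polar. By countable subadditivity, so is the set where the Taylor series diverges.

Conversely, let $E$ be polar. Choose open sets $O_k\supset E$ and admissible functions $u_k$ for them with $\|u_k\|_\mu\le2^{-k}$. Let $u=\sum_{k\ge1}u_k$ and $f=u+i\tilde u\in\cD(\mu)$. For $\zeta\in E$ we have $\re f(r\zeta)\ge\sum_k\omega_{r\zeta}(O_k)\to\infty$ as $r\to1$. By Abel's theorem, the Taylor series of $f$ diverges at $\zeta$. \qed

\subsection{An explicit test for polarity}

We end with a description of the closed polar sets, obtained by a standard duality argument. With $V$ and $dA_1$ as in Section 5, define the energy of a probability measure $\nu$ on $\T$ by
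\[
I_\mu(\nu):=1+\int_\D|\gamma_\nu|^2\,\frac{dA_1}V,\qquad\gamma_\nu(z):=\int_\T\frac{2\zeta-z}{(\zeta-z)^2}\,d\nu(\zeta)=\sum_{n\ge0}(n+2)\,\widehat\nu(n+1)z^n .
\]
For $\mu=m$ this is comparable to one plus the logarithmic energy. For $\mu=0$ it is comparable to $\sum_n|\widehat\nu(n)|^2$.

We use the B\'ekoll\'e--Bonami theorem \cite{Bek,RTW}: for a weight $U$ on $\D$, the Bergman projection $\Pi_1$ of $L^2(dA_1)$ is bounded on $L^2(U\,dA_1)$ as soon as
\begin{equation}\label{B2}
\sup_{a\in\D}\frac1{A_1(Q_a)^2}\int_{Q_a}U\,dA_1\int_{Q_a}\frac{dA_1}U<\infty,
\end{equation}
and its norm is bounded in terms of this supremum alone.

\begin{prop}\label{energy}
Let $E\subset\T$ be closed and nonempty. Then $1/c_\mu(E)\asymp\inf_\nu I_\mu(\nu)$, where $\nu$ runs over the probability measures on $E$. In particular, $E$ is polar if and only if all these measures have infinite energy.
\end{prop}

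\begin{proof}
Let $\mathcal B$ be the set of real trigonometric polynomials $p$ with $\|p\|_\mu\le1$. By the minimax theorem,
\[
\lambda:=\sup_{p\in\mathcal B}\min_Ep=\inf_\nu\sup_{p\in\mathcal B}\int p\,d\nu .
\]
If $p\in\mathcal B$ and $p>s>0$ on $E$, then $|p|/s$ is admissible for $\{p>s\}$. Hence $c_\mu(E)\le\lambda^{-2}$. If $u$ is admissible for an open neighborhood of $E$, then $u_r>1/2$ on $E$ for $r$ close to $1$. So some Fourier sum $p$ of $u_r$ satisfies $p>1/2$ on $E$ and $\|p\|_\mu\le3\|u\|_\mu$. It follows that $\lambda^2\asymp1/c_\mu(E)$.

By passing from $p$ to $p+i\tilde p$, it remains to show that the functional $f\mapsto\int f\,d\nu$, defined on polynomials, has norm $\asymp I_\mu(\nu)^{1/2}$ in $\cD(\mu)$. Comparing Taylor coefficients gives
\begin{equation}\label{functional}
\int f\,d\nu=f(0)+\int_\D f'\,\overline{\gamma_\nu}\,dA_1,
\end{equation}
and also $\cD_0(f)\le2\int|f'|^2dA_1$ for every $f\in H^2$. Applying the latter to $f\circ\tau_\zeta$ for $\zeta\in\D$, and using \eqref{area} and \eqref{kernel}, we obtain
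\[
\|f\|_\mu^2\asymp|f(0)|^2+\int_\D|f'|^2V\,dA_1 .
\]
The upper bound for the norm now follows from \eqref{functional} and the Cauchy--Schwarz inequality.

Conversely, suppose that the functional has finite norm $M$. Then $M\ge1$, and by the Riesz representation theorem there is $\Gamma$ such that $\int|\Gamma|^2V^{-1}dA_1\lesssim M^2$ and $\int q\,\overline\Gamma\,dA_1=\int q\,\overline{\gamma_\nu}\,dA_1$ for all polynomials $q$. The last identity means that $\gamma_\nu=\Pi_1\Gamma$. On $Q_a$ we have $|e_a'|\ge|a|/(9(1-|a|^2))$, so \eqref{box} and \eqref{test} give
\[
\int_{Q_a}V\,dA_1\lesssim(1-|a|)^3V(a),\qquad\int_{Q_a}\frac{dA_1}V\lesssim\frac{(1-|a|)^3}{V(a)}.
\]
(The case $a=0$ follows by continuity.) Thus $U=1/V$ satisfies \eqref{B2} with an absolute bound, and therefore $I_\mu(\nu)\lesssim M^2$.
\end{proof}

\end{document}
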